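# Determinacy of Kolmogorov's Hierarchy of R-sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large cardinal strength of determinacy for Kolmogorov's R-sets. The R-sets of finite level are determined if and only if, for each $n$, every real lies in an inner model with $n$ strong cardinals. A transfinite form of this equivalence holds for the whole hierarchy, and infinitely many strong cardinals suffice to unravel every R-set. The main new tool is that one strong cardinal carries Martin's unravelling property through an arbitrary non-monotone induction.

## 1. Introduction

The aim of this paper is the theorem below. Here $\mathbf R_\alpha$ is the $\alpha$th level of Kolmogorov's hierarchy, indexed so that $\mathbf R_0=\mathbf\Sigma^1_1$ and the complements of the $\mathbf R_1$ sets are the $\mathbf\Sigma^1_1$-inductive sets. *Depth* measures chains of partially strong cardinals. Both notions are defined in Section 2. We work in ZFC, and all determinacy hypotheses are boldface.

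**Theorem 1.1.**

1. *If there are infinitely many strong cardinals, then every R-set can be unravelled, and so is determined.*
2. *Let $1\le n<\omega$. If there are $n+1$ strong cardinals, then $\mathrm{Det}(\mathbf R_n)$ holds. If $\mathrm{Det}(\mathbf R_n)$ holds, then every real lies in a transitive model of ZFC with $n$ strong cardinals.*
3. *All R-sets of finite level are determined if and only if, for each $n$, every real lies in an inner model with $n$ strong cardinals.*
4. *All R-sets are determined if and only if, for each $\alpha<\omega_1$, every real lies in an inner model with a cardinal of depth $\alpha$.*

Strong cardinals therefore do for Kolmogorov's hierarchy what Woodin cardinals do for the projective hierarchy (see [14]). By the incompleteness theorem, the number $n+1$ in part 2 cannot be lowered.

The programme of matching determinacy below $\mathbf\Delta^1_2$ with large cardinals begins with the Martin–Harrington equivalence of $\mathrm{Det}(\mathbf\Pi^1_1)$ and the existence of sharps for reals [5]. Martin continued it through the difference hierarchy on $\mathbf\Pi^1_1$, and we shall use one of his results [12, Chapter 5].

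**Theorem** (Martin). *If $\alpha\text{-}\mathbf\Pi^1_1$ determinacy holds for all countable $\alpha$, then for each $n$ every real lies in an inner model with $n$ measurable cardinals.*

Le Sueur [10] gave upper bounds for classes between the levels $\omega^2$ and $\omega^2+1$. He asked for minimal hypotheses, and for hypotheses proving the determinacy of similar classes. We take up the same questions for much larger classes.

Beyond the difference hierarchy, Steel [17] obtained lower bounds in the region of $o(\kappa)=\kappa^{++}$. Neeman [15, 16] matched them by unravelling co-analytic sets, and Hachtman [4] refined this analysis.

**Theorem** (Neeman). *Suppose every subset of $V_{\kappa+1}$ belongs to the ultrapower by some measure on $\kappa$. Then all sets in the $\sigma$-algebra generated by $\mathbf\Pi^1_1$ are determined.*

Neeman's method also handles the Suslin operation, and we claim no novelty for the C-sets, which that operation generates. All of these lie properly inside $\mathbf R_1$. Higher up, the closest earlier result is a lower bound [21].

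**Theorem** (Welch). *If the sets given by non-monotone $\mathbf\Pi^1_1$ inductions are determined, then there is an inner model with a strong cardinal.*

Welch also obtained a proper class of strong cardinals from the determinacy of the arithmetically quasi-inductive sets. The R-sets are $\mathbf\Delta^1_2$, so their determinacy was known from a Woodin cardinal with a measurable above it.

We derive Theorem 1.1 from the following statement, in which $\mathbf\Delta_\alpha$ is the self-dual part of $\mathbf R_\alpha$.

**Theorem 1.2.** *Let $\alpha<\omega_1$.*

(a) *If there is a cardinal of depth $\alpha+1$, then every set in the $\sigma$-algebra generated by $\mathbf R_\alpha$ can be unravelled.*

(b) *If $\mathrm{Det}(\mathbf\Delta_{\alpha+1})$ holds, then every real lies in an inner model with a cardinal of depth $1+\alpha$.*

Section 2 gives the definitions and Section 3 proves (a). Section 4 bounds the length of comparisons of mice by chains of $\Sigma_1$-elementary levels of $L[z]$. Section 5 uses this bound to prove (b), and then deduces Theorem 1.1. The proofs of (a) and (b) do not depend on each other.

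## 2. Preliminaries

### 2.1 The R-hierarchy

In this subsection a *map* is a monotone function $\Theta:\mathcal P(I)\to\mathcal P(I')$ with $I,I'$ countable. Its *coordinates* are the conditions "$i\in\Theta(Y)$". Its *dual* is $\Theta^\circ(Y)=\neg\Theta(\neg Y)$, where $\neg$ denotes complementation. We write lfp and gfp for least and greatest fixed points.

**Definition 2.1.** For $\alpha<\omega_1$, let $\mathcal I_\alpha$ be the least class of maps which

(a) contains each map whose coordinates are conjunctions or disjunctions, possibly empty or infinite, of conditions "$i\in Y$";

(b) contains the members of $\mathcal I_\beta$ and their duals, for $\beta<\alpha$;

(c) is closed under composition and under forming countable tuples;

(d) contains $Z\mapsto\operatorname{lfp}\Theta(\cdot,Z)$ whenever it contains $\Theta$.

The class $\check{\mathbf R}_\alpha$ consists of the sets $\{w\subseteq\omega: i\in\Theta(w,\neg w)\}$ with $\Theta\in\mathcal I_\alpha$. The class $\mathbf R_\alpha$ consists of their complements, and $\mathbf\Delta_\alpha=\mathbf R_\alpha\cap\check{\mathbf R}_\alpha$. An *R-set* is a member of some $\mathbf R_\alpha$. Points of $\omega^\omega$ are identified with their graphs.

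This is the fixed point form of the classical definition. Kolmogorov's R-transform of a set operation is a greatest fixed point over $\omega^{<\omega}$, and every greatest fixed point unfolds into that form. See [7, Chapter V] and [2]; the indexing varies between authors.

Call a function $\mathbf\Delta_\alpha$ if all its coordinates are. We need three elementary facts.

**(R1)** $\check{\mathbf R}_0=\mathbf\Pi^1_1$, and $\mathbf\Delta_\alpha$ is a $\sigma$-algebra including $\mathbf R_\beta$ for $\beta<\alpha$. The class $\check{\mathbf R}_\alpha$ is closed under preimages by $\mathbf\Delta_\alpha$ functions, so these functions are closed under composition. Indeed, for such a function $F$ the pair $(F(w),\neg F(w))$ is given by an $\mathcal I_\alpha$ map of $(w,\neg w)$.

**(R2)** Each coordinate of a map in $\mathcal I_\alpha$ is a coordinate of some $Z\mapsto\operatorname{lfp}\Theta(\cdot,Z)$, where all coordinates of $\Theta$ are of kind (a) or (b). This is the usual merging of nested least fixed points into one simultaneous induction.

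**(R3)** A map in $\mathcal I_\alpha$ is evaluated from a real code by a recursion absolute to transitive models of $\mathrm{ZFC}^-$. Its graph is therefore $\Delta^1_2$ in the code.

### 2.2 Chains of Strong Cardinals

We use the following standard facts. If $\kappa$ is strong, then $V_\kappa\prec_{\Sigma_2}V$, and $\kappa$ is strong in $V_\lambda$ for every inaccessible $\lambda>\kappa$. If $\kappa$ is strong in $V_\lambda$ and $\lambda$ is strong, then $\kappa$ is strong.

**Definition 2.2.** A cardinal $\kappa$ *has depth $\alpha$* if it is inaccessible and, for each $\beta<\alpha$, there is $\lambda>\kappa$ of depth $\beta$ such that $\kappa$ is strong in $V_\lambda$.

A cardinal of depth $\alpha$ also has every smaller depth. Depth is upwards absolute from $V_\mu$ for inaccessible $\mu$. For finite $n$, a cardinal $\kappa_0$ has depth $n$ just when there are $\kappa_0<\dots<\kappa_n$ with $\kappa_n$ inaccessible and the others strong in $V_{\kappa_n}$. If $\kappa_0<\kappa_1<\cdots$ are all strong, then by induction on $\alpha$ each of them has every depth $\alpha$.

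### 2.3 Coverings

Game trees are nonempty and have no terminal nodes. *Round $k$* consists of move $2k$, by I, and move $2k+1$, by II. We put $T/p=\{u:p^\frown u\in T\}$. A *projection* is a length-preserving, order-preserving function between trees; it also acts on branches. For a strategy $\sigma$, let $\sigma|m$ be its restriction to positions of length less than $m$.

A *covering* of $T$ is a triple $(\tilde T,\pi,\varphi)$ such that:

- $\pi:\tilde T\to T$ is a projection;
- $\varphi$ sends strategies in $\tilde T$ to strategies for the same player in $T$, and $\varphi(\Sigma)|m$ depends only on $\Sigma|m$;
- every play consistent with $\varphi(\Sigma)$ is the projection of a play consistent with $\Sigma$.

It is a *$k$-covering* if it changes nothing in the first $k$ rounds. It *unravels* $A\subseteq[T]$ if $\pi^{-1}[A]$ is clopen, in which case $A$ is determined. The following facts are due to Martin [11]; see [8, 20.6–20.8].

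**(C1)** Coverings compose. If $T_{k+1}$ is a $k$-covering of $T_k$ for each $k$, then the inverse limit covers every $T_k$, with commuting projections.

**(C2)** Every Borel subset of $[T]$ has a $k$-covering in which membership is decided by the end of round $k$. (The bound comes from the construction for closed sets in [8, 20.7].)

**Definition 2.3.** Let $\kappa$ be inaccessible or $\mathrm{Ord}$. A subset $A$ of Cantor space is in $\mathbf U_\kappa$ if, for each tree $T\in V_\kappa$ and each continuous $f$ from $[T]$ to Cantor space, some covering in $V_\kappa$ unravels $f^{-1}[A]$.

**Lemma 2.4.** *Let $A_k\in\mathbf U_\kappa$ for $k<\omega$, and let $T,f$ be as above. There is a covering in $V_\kappa$ in which, for every $k$, membership in $f^{-1}[A_k]$ is decided by the end of round $k$. Moreover, $\mathbf U_\kappa$ is a $\sigma$-algebra containing the Borel sets.*

*Proof.* Start with $T_0=T$. Given $T_k$, unravel the preimage of $A_k$ separately in each $T_k/p$ with $|p|=2k$. These coverings combine into a $k$-covering. Apply (C2) to it to get $T_{k+1}$, and finally apply (C1).

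In the resulting tree the preimage of $\bigcup_kA_k$ is open, so the second assertion follows from (C2). ∎

## 3. Obtaining Coverings

Let $\Gamma:\mathcal P(\omega)^2\to\mathcal P(\omega)$ satisfy $X\subseteq\Gamma(w,X)$. We do not assume that $\Gamma$ is monotone. Its *stages* at $w$ are
$$\Gamma^0(w)=\varnothing,\qquad \Gamma^{\xi+1}(w)=\Gamma(w,\Gamma^\xi(w)),$$
with unions at limits. The last stage $\Gamma^\infty(w)$ is the only one which is a fixed point. The stages form a continuous wellordered chain, and hence a closed subset of Cantor space.

**Theorem 3.1.** *Let $\lambda$ be inaccessible or $\mathrm{Ord}$, and let $\kappa$ be strong in $V_\lambda$. If the coordinates of $\Gamma$ are in $\mathbf U_\lambda$, then those of $\Gamma^\infty$ are in $\mathbf U_\kappa$.*

For the proof we work in $V_\lambda$, so that $\kappa$ is strong. Fix $T\in V_\kappa$ and a continuous $f:[T]\to\mathcal P(\omega)$. For $x\in[T]$ write $\Gamma_x(X)=\Gamma(f(x),X)$, and call the sets $\Gamma^\xi_x=\Gamma^\xi(f(x))$ the *stages for $x$*. It suffices to find a covering, of any size, on which $x\mapsto\Gamma^\infty_x$ becomes continuous. The existence of such a covering is a $\Sigma_2$ statement, so it reflects to $V_\kappa$.

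We use Martin's device of claims which the opponent accepts or rejects. As in Neeman's work, an elementary embedding enters into the translation of strategies. Here a claim is a set of small games into which play may be transferred. We unravel one step of $\Gamma$ over the whole tree of claims. The embedding then lets us treat the resulting large game as one of the small ones.

### 3.1 The Auxiliary Tree

We define a tree $P$ by recursion. Each position $q\in P$ of length $2k$ carries a tree $U_q\in V_\kappa$, an order-preserving $e_q:U_q\to T$ which raises lengths by $2k$, and a function $g_q:[U_q]\to\mathcal P(\omega)$. These satisfy:

(i) $g_q(u)$ is a stage for $e_q(u)$;

(ii) for all $m$, the set $g_q(u)\cap(k+m)$ depends only on $u{\restriction}2m$.

By (ii), $X_q=g_q(u)\cap k$ does not depend on $u$. At the start $U_\varnothing=T$, $e_\varnothing$ is the identity, and $g_\varnothing$ is constantly $\varnothing$.

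Let $\langle a\rangle\in U_q$. An *option at $(q,a)$* is a tuple $(b,U',h,g')$ such that:

- $\langle a,b\rangle\in U_q$, the tree $U'$ is in $V_\kappa$, and $h:U'\to U_q/\langle a,b\rangle$ is a projection;
- with $e'(u)=e_q(\langle a,b\rangle^\frown h(u))$, the triple $(U',e',g')$ satisfies (i) and (ii) for $k+1$;
- $g'(u)\cap k=X_q$ for all $u\in[U']$.

For each legal $b$ there is a *trivial* option, with $U'=U_q/\langle a,b\rangle$, $h$ the identity and $g'(u)=g_q(\langle a,b\rangle^\frown u)$.

At $q$, player I plays $(a,S)$, where $S$ is a set of options at $(q,a)$. Player II then either

- plays $(\text{accept},b)$, adopting the trivial option for $b$; or
- plays $(\text{reject},o)$ with $o\in S$, adopting $o$.

The new position $q'$ carries the triple $(U',e',g')$ of the adopted option.

Every $r\supseteq q$ in $P$ induces a position $r^q\in U_q$ of length $|r|-|q|$. It is $\varnothing$ if $r=q$, it is $\langle a\rangle$ after I's move, and it is $\langle a,b\rangle^\frown h(r^{q'})$ if $r\supseteq q'$. Write $\bar r=r^\varnothing$. Then $r\mapsto\bar r$ projects $P$ to $T$, and $e_q(r^q)=\bar r$. The same notation applies to branches.

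For $y\in[P]$ put $X(y)=\bigcup_kX_{y\restriction2k}$. Thus $X(y)\cap k=X_{y\restriction2k}$.

**Lemma 3.2.** *$X(y)$ is a stage for $\bar y$.*

*Proof.* For $q=y{\restriction}2k$, the set $g_q(y^q)$ is a stage for $\bar y$ which agrees with $X(y)$ below $k$. The set of stages is closed. ∎

### 3.2 Exits

By Lemma 2.4 there is a covering $(\tilde P,\pi,\varphi)$ of $P$ such that, setting
$$G(z)=\Gamma_{\overline{\pi(z)}}\bigl(X(\pi(z))\bigr)\qquad(z\in[\tilde P]),$$
the set $G(z)\cap k$ depends only on $z{\restriction}2k$. Choose a limit ordinal $\theta>\kappa$ with $\tilde P\in V_\theta$. Fix an elementary $j:V\to M$ with critical point $\kappa$, such that $V_\theta\subseteq M$ and $j(\kappa)>\theta$.

Say that $z$ *exits at $n$* if $n=\min(G(z)\setminus X(\pi(z)))$. This depends only on $z{\restriction}(2n+2)$. In this case we call $p=z{\restriction}(2n+4)$ an *exit*. The extra round is what makes the recursion in Section 3.3 wellfounded. Distinct exits are incompatible.

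Given an exit $p$ at $n$, let $q=\pi(p){\restriction}2n$. Let $(a,S)$ be I's next move in $\pi(p)$, and let $b$ be the second move of $\pi(p)^q$. Define $o_p=(b,\tilde P/p,h,g')$ by
$$\langle a,b\rangle^\frown h(u)=\pi(p^\frown u)^q{\restriction}(|u|+2)\quad(u\in\tilde P/p),$$
$$g'(u)=G(p^\frown u)\quad(u\in[\tilde P/p]).$$

This tuple meets every requirement on an option at $(q,a)$, except that its tree may be too large. Condition (i) holds by Lemma 3.2, since $\Gamma_x$ sends stages to stages. Condition (ii) holds by the choice of $\tilde P$. Finally, $g'(u)\cap n=X_q$ by the minimality of $n$.

Now $o_p\in V_\theta$, and $j$ fixes $T,f,\Gamma,U_q,e_q$ and $g_q$. Hence **in $M$, the tuple $o_p$ is an option at $(j(q),a)$ in the tree $j(P)$.** We *award* $p$ to I if $o_p\in j(S)$, and to II otherwise.

A strategy in $\tilde P$ is *safe* if every exit consistent with it is awarded to its owner.

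### 3.3 Translating Strategies

Let $\sigma$ be a strategy in $P$. We define when a round beginning at $r$ is *canonical* for $\sigma$.

- If $\sigma$ belongs to I, the round is canonical when I follows $\sigma$ and II accepts.
- If $\sigma$ belongs to II, let $S_\sigma(r,a)$ be the set of options $o$ at $(r,a)$ such that $\sigma$ answers no move $(a,S')$ at $r$ by $(\text{reject},o)$. The round is canonical when I plays some $(a,S_\sigma(r,a))$ and II follows $\sigma$. Her answer is necessarily an acceptance.

Playing only canonical rounds from a position $r$ of even length defines a strategy $\sigma^r$ in $U_r$. Each play $u$ consistent with $\sigma^r$ gives a *canonical extension* $y\supseteq r$, which satisfies $\bar y=e_r(u)$ and $X(y)=g_r(u)$. The restriction $\sigma^r|m$ depends only on $\sigma|(|r|+m)$.

Now let $\Sigma$ be a strategy in $\tilde P$. We define a strategy $\hat\Sigma$ in $\tilde P$ simultaneously with $\sigma=\varphi(\hat\Sigma)$. Let $p$ be an exit, with $n,q,a$ as above. Call $p$ *usable* if, for some $S'\in M$,
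$$r_p=j(q)^\frown\langle(a,S'),(\text{reject},o_p)\rangle$$
is a position of $j(P)$ consistent with $j(\sigma)$. Take the first such $S'$ in a fixed wellordering. The tree carried by $r_p$ is $\tilde P/p$. After a usable exit $p$, let $\hat\Sigma$ follow $j(\sigma)^{r_p}$, as computed in $M$. At all other positions let $\hat\Sigma$ agree with $\Sigma$.

This is a legitimate recursion on length. Since $|r_p|=|p|-2$, the value of $\hat\Sigma$ at a position of length $m$ uses only $j(\sigma|(m-1))$, and $\sigma|(m-1)$ is determined by $\hat\Sigma|(m-1)$.

Put $\Phi(\Sigma)=\sigma^\varnothing$, a strategy in $T$. The recursion shows that $\Phi(\Sigma)|m$ depends only on $\Sigma|m$.

Call $y\in[P]$ *good* if it is consistent with $\sigma$ and round $k$ of $y$ is canonical for every $k\notin X(y)$. The good plays form a closed set.

**Lemma 3.3.** *Suppose $\Sigma$ is safe and $y$ is good. Put $x=\bar y$ and $X=X(y)$, and suppose $n=\min(\Gamma_x(X)\setminus X)$ exists. Then there is a good $y'$ with*
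$$y'{\restriction}2n=y{\restriction}2n,\qquad \overline{y'}=x,\qquad X(y')=\Gamma_x(X).$$

*Proof.* Lift $y$ to a play $z$ consistent with $\hat\Sigma$. Then $z$ exits at $n$. Its exit $p$ is consistent with $\Sigma$, so it is awarded to the owner of $\Sigma$. Let $q=y{\restriction}2n$, and let $(a,S)$ be I's next move in $y$. Round $n$ of $y$ is canonical, because $n\notin X$. Also $j(q)$ is consistent with $j(\sigma)$.

If $\Sigma$ belongs to I, then $j(\sigma)$ plays $(a,j(S))$ at $j(q)$, and $o_p\in j(S)$. If $\Sigma$ belongs to II, then $o_p\notin j(S)=S_{j(\sigma)}(j(q),a)$, so $j(\sigma)$ answers some $(a,S')$ by $(\text{reject},o_p)$. In both cases $p$ is usable.

Thus $z=p^\frown u$ with $u$ consistent with $j(\sigma)^{r_p}$, and $u\in V_\theta\subseteq M$. In $M$, let $y^*$ be the canonical extension of $r_p$ along $u$. It extends $j(q)$, is consistent with $j(\sigma)$, projects to $x$, and satisfies $X(y^*)=G(z)=\Gamma_x(X)$.

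Moreover $y^*$ is good for $j(\sigma)$. For rounds before $n$ this is inherited from $q$. There is no requirement on round $n$, since $n\in X(y^*)$. All later rounds are canonical.

So in $M$ there is a good play extending $j(q)$ with the two required values. Since $j$ fixes $x$ and $\Gamma_x(X)$, elementarity gives $y'$. ∎

**Lemma 3.4.** *If $\Sigma$ is safe and $x$ is consistent with $\Phi(\Sigma)$, then there is a play $z$ consistent with $\Sigma$ which has no exit and satisfies $\overline{\pi(z)}=x$.*

*Proof.* We construct good plays $y_\xi$ which project to $x$ and satisfy $X(y_\xi)=\Gamma_x^\xi$, stopping when the last stage is reached. Let $y_0$ be the canonical extension of $\varnothing$ along $x$. Obtain $y_{\xi+1}$ from $y_\xi$ by Lemma 3.3, and let $n_\xi$ be the integer used.

The $n_\xi$ are distinct, since $n_\xi\in\Gamma_x^{\xi+1}\setminus\Gamma_x^\xi$. Hence the first $k$ rounds change at most $k$ times. At a limit we may therefore take the limit of the earlier plays. It is good, and it has the required values by continuity.

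We end with a good $y$ such that $X(y)=\Gamma^\infty_x$. Lift it to a play $z$ consistent with $\hat\Sigma$. Since $X(y)$ is a fixed point, $z$ has no exit. It is therefore consistent with $\Sigma$. ∎

### 3.4 The Covering

*Proof of Theorem 3.1.* For each player $i$, let $W_i$ be the set of positions of $\tilde P$ from which $i$ can force the play to contain an exit awarded to $i$. A strategy doing this from the empty position would be safe and would have no play without an exit. This contradicts Lemma 3.4, so $\varnothing\notin W_{\rm I}\cup W_{\rm II}$.

Let $P^*$ consist of the positions with no initial segment in $W_{\rm I}\cup W_{\rm II}$. Suppose $i$ is to move at a position of $P^*$. No move leads into $W_i$, and not every move leads into the opponent's set. Hence $P^*$ has no terminal nodes.

A strategy $\Sigma^*$ for $i$ in $P^*$ extends to a safe strategy $\Sigma$ in $\tilde P$. If the opponent leaves $P^*$, the position enters $W_i$, and $i$ then follows a fixed strategy forcing an exit awarded to $i$. The plays of $\Sigma$ without exits are exactly the plays of $\Sigma^*$.

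By Lemma 3.4, the tree $P^*$, the projection $z\mapsto\overline{\pi(z)}$ and the translation $\Sigma^*\mapsto\Phi(\Sigma)$ form a covering of $T$.

Let $z\in[P^*]$ project to $x$. Then $X(\pi(z))$ is a stage for $x$ by Lemma 3.2, and it is a fixed point because $z$ has no exit. So $\Gamma^\infty_x=X(\pi(z))$, which is continuous in $z$. ∎

*Proof of Theorem 1.2(a).* We show by induction that if $\kappa$ has depth $\alpha+1$, then all coordinates of maps in $\mathcal I_\alpha$ lie in $\mathbf U_\kappa$. This suffices by Lemma 2.4.

Take $\lambda$ of depth $\alpha$ with $\kappa$ strong in $V_\lambda$, and let $\Theta$ be as in (R2). Its coordinates are in $\mathbf U_\lambda$, by Lemma 2.4 and the induction hypothesis. Now apply Theorem 3.1 to $\Gamma(Z,Y)=Y\cup\Theta(Y,Z)$. ∎

**Corollary 3.5.** *If there are $n+1$ strong cardinals, then every $\mathbf R_n$ set can be unravelled.*

*Proof.* Use the same induction, beginning at the largest of the cardinals with $\lambda=\mathrm{Ord}$. ∎

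## 4. Bounding Comparisons

The idea of bounding a comparison by a reflecting ordinal is Steel's [17], and Welch [21] extended it to mice with strong cardinals. We need a bound for each depth.

We use premice over a real $x$, following [19], with the usual squashing of type III premice. We assume that $x$ codes a wellordering longer than every depth under discussion. An *$\omega$-premouse* is a sound $x$-premouse with $\rho_\omega=\omega$. Such a structure is pointwise definable. *Iterable* means iterable for finite stacks of countable normal trees.

### 4.1 Branches

Let $\mathcal T$ be a normal tree of limit length, with models $M_\xi$, extenders $E_\xi$ and common part model $Q$. Put $\kappa_\xi=\operatorname{crit}(E_\xi)$, $\nu_\xi=\nu(E_\xi)$ and $\nu_{<\xi}=\sup_{\eta<\xi}\nu_\eta$. We use the following standard consequences of normality and the initial segment condition.

**(T1)** We have $\nu_\xi<\operatorname{lh}(E_\xi)\le\nu_{\xi+1}$. The models $M_\xi$ and $Q$ agree below $\operatorname{lh}(E_\xi)$, which is a cardinal of $Q$. If $\eta$ is the $\mathcal T$-predecessor of $\xi+1$, then $\nu_{<\eta}\le\kappa_\xi<\nu_\eta$. In particular, a branch embedding $i_{\eta\zeta}$ is the identity on $\nu_{<\eta}$.

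**(T2)** The cardinal $\kappa_\xi$ is inaccessible in $Q$. It is strong in $Q|\mu$ whenever $\kappa_\xi<\mu<\nu_\xi$ and $\mu$ is inaccessible in $Q$.

Say that $\kappa$ is *strong below $\theta$* if it is inaccessible in $Q$ and strong in $Q|\mu$ for every $Q$-inaccessible $\mu\in(\kappa,\theta)$. A *branch* is either a set $[0,\eta]_{\mathcal T}$ or a cofinal branch. Branches are closed below their suprema.

The next lemma is a local form of the zipper argument of Martin and Steel [13].

**Lemma 4.1.** *Let $\xi_0<\xi<\zeta$, and let $b,c$ be branches with suprema at least $\zeta$. Suppose $\xi_0\in b$ and $\xi\in c\setminus b$. Then some $\kappa\in[\nu_{<\xi_0},\nu_\xi)$ is strong below $\nu_{<\zeta}$.*

*Proof.* The branches have no common point $\ge\xi$. Let $\eta_0+1$ be the least point of $b$ above $\xi$. As long as $\eta_k+1<\zeta$, let $\eta_{k+1}+1$ be the least point above $\eta_k+1$ on the other branch. If this continues forever, then $\sup_k\eta_k=\zeta$, since a smaller supremum would lie on both branches. In either case $\sup_k\nu_{\eta_k}\ge\nu_{<\zeta}$.

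The predecessor of $\eta_0+1$ lies in $[\xi_0,\xi)$, and that of $\eta_{k+1}+1$ lies in $[\xi_0,\eta_k]$. By (T1),
$$\nu_{<\xi_0}\le\kappa_{\eta_0}<\nu_\xi,\qquad \nu_{<\xi_0}\le\kappa_{\eta_{k+1}}<\nu_{\eta_k}.$$
By induction on $k$, using (T2) and the transitivity of strongness from Section 2.2, $\min_{l\le k}\kappa_{\eta_l}$ is strong below $\nu_{\eta_k}$. Take $\kappa=\min_k\kappa_{\eta_k}$. ∎

**Corollary 4.2.** *If $\mathcal T$ has two cofinal branches, then for each $\alpha$ under discussion some $Q|\kappa_\xi$ has a cardinal of depth $\alpha$.*

*Proof.* By Lemma 4.1 and its proof, the set $K$ of critical points which are strong below the height of $Q$ is cofinal in $Q$. We show by induction on $\alpha$ that, for $\kappa<\kappa'$ in $K$, the cardinal $\kappa$ has depth $\alpha$ in $Q|\kappa'$.

Let $\beta<\alpha$, and take $\kappa'<\kappa''<\mu$ in $K$. In $Q|\kappa''$ there is a $\lambda$ of depth $\beta$ with $\kappa$ strong in $V_\lambda$, namely $\kappa'$. The existence of an inaccessible rank containing such a $\lambda$ is a $\Sigma_2$ statement in $Q|\mu$. It reflects to $Q|\kappa'$. ∎

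### 4.2 The Comparison Process

Let $M,N$ be $\omega$-premice, and let the real $z$ compute $x$ and codes for both. We compare them by least disagreement, building $\omega$-maximal trees $\mathcal T$ on $M$ and $\mathcal U$ on $N$.

At a limit stage $s$, let $s^+$ be the least $z$-admissible ordinal above $s$. For each tree of limit length we choose the first cofinal branch in $J_{s^+}[z]$, in the order of construction. The process *fails* on a side if there is no such branch, if the branch drops infinitely often, or if at any stage a new model on that side is illfounded. It *succeeds* if one last model is an initial segment of the other. In each of these cases it *stops*.

We take two facts from the proofs of Theorem 3.11 and Corollary 3.12 of [19]. They need only the wellfoundedness of the models in the two trees.

**(T3)** An extender used in $\mathcal T$ is never compatible with one used in $\mathcal U$.

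**(T4)** If the process succeeds, then $M\trianglelefteq N$ or $N\trianglelefteq M$.

Let $D_1(z)$ be the class of $z$-admissible ordinals above $\omega$, together with their limits.

**Lemma 4.3.** *Suppose $\delta\in D_1(z)$ and the process does not stop before stage $\delta$. Then the sequence of stages before $\delta$ is uniformly $\Sigma_1$ over $J_\delta[z]$, and its proper initial segments belong to $J_\delta[z]$. The trees built in these stages both have length $\delta$. They have the same common part $Q_\delta$, of height $\delta$, and their critical points are cofinal in $\delta$.*

*Proof.* It is enough to treat admissible $\delta$. An admissible set contains the transitive collapse of each truly wellfounded extensional relation belonging to it. So the first assertion follows by $\Sigma_1$ recursion.

The indices of disagreement increase, so they are cofinal in $\delta$. At each stage both current models have height at least the current index. Neither tree can therefore stop growing, and by admissibility both have length $\delta$. Their common parts coincide because we iterate the least disagreement. For the last assertion, apply (T1) along the branches $[0,\xi)$ for limit $\xi<\delta$. ∎

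### 4.3 Reflection

**Definition 4.4.** For $\alpha\ge1$, let $D_{\alpha+1}(z)$ consist of those $\delta^*>0$ such that for every $\theta<\delta^*$ there are $\gamma,\delta$ with
$$\theta<\gamma<\delta<\delta^*,\qquad \delta\in D_\alpha(z),\qquad J_\gamma[z]\prec_{\Sigma_1}J_\delta[z].$$
For limit $\alpha$, let $D_\alpha(z)$ consist of the limit points of $\bigcap_{1\le\beta<\alpha}D_\beta(z)$.

Each such $\gamma$ is $z$-admissible. So for $\alpha>1$ the members of $D_\alpha(z)$ are limits of $z$-admissibles. Each $D_\alpha(z)$ is closed. If $z\le_Tw$ then $D_\alpha(w)\subseteq D_\alpha(z)$, because $J_\delta[z]$ is uniformly $\Sigma_1$-definable in $J_\delta[w]$.

An *$\alpha$-barrier* of $Q$ is an interval $(\theta,\mu)$ such that $\mu$ is inaccessible in $Q$ and, for each $\beta<\alpha$, the model $Q|\mu$ has a cardinal of depth $\beta$ above $\theta$. If $\kappa\le\theta$ is strong in $Q|\mu$, it follows that $\kappa$ has depth $\alpha$ there.

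**Theorem 4.5.** *If $\delta\in D_\alpha(z)$ and the process does not stop before $\delta$, then $Q_\delta$ has an $\alpha$-barrier $(\theta,\mu)$ for every $\theta<\delta$.*

*Proof.* We use induction on $\alpha$. The case $\alpha=1$ follows from Lemma 4.3.

Suppose $\alpha$ is a limit. Take $\delta'\in(\theta,\delta)$ lying in $D_\beta(z)$ for all $1\le\beta<\alpha$. By induction, any $Q_\delta$-inaccessible $\mu>\delta'$ works.

For the step from $\alpha$ to $\alpha+1$, let $\theta<\gamma<\delta$ be as in Definition 4.4. The process continues past stage $\delta$. It suffices to find an $(\alpha+1)$-barrier $(\theta,\mu)$ in $Q=Q_\delta$, so suppose there is none. We show that the main branches can then be recognised in a $\Sigma_1$ way, and run the usual termination argument.

Call $\xi$ *confirmed* in $\mathcal T$ if there are $\eta>_{\mathcal T}\xi$ and an $\alpha$-barrier $(\nu_\xi,\mu)$ with $\mu<\nu_{<\eta}$. By (T1) and Lemma 4.3 this is a $\Sigma_1$ condition, given by the same formula over $J_\gamma[z]$ and $J_\delta[z]$. By the induction hypothesis, every point of $[0,\delta)_{\mathcal T}$ is confirmed in $J_\delta[z]$.

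Let $b=[0,\gamma)_{\mathcal T}$. Fix $\xi_0\in b$ beyond all drops on $b$, with $\nu_{<\xi_0}>\theta$.

*Every $\xi>\xi_0$ which is confirmed in $J_\gamma[z]$ belongs to $b$.* Otherwise let $\eta,\mu$ confirm $\xi$, and apply Lemma 4.1 to $[0,\gamma]_{\mathcal T}$ and $[0,\eta]_{\mathcal T}$ with $\zeta=\eta$. This gives $\kappa\in(\theta,\nu_\xi)$ which is strong in $Q|\mu$. Then $\kappa$ has depth $\alpha$ in $Q|\mu$, contrary to our supposition.

The same holds for $\mathcal U$, whose corresponding objects we mark with primes. Since $J_\gamma[z]\prec_{\Sigma_1}J_\delta[z]$, we obtain the following principle.

$(*)$ *Let $\chi$ be $\Sigma_1$ with parameters in $J_\gamma[z]$. Suppose $\chi(\xi,\xi')$ holds in $J_\delta[z]$ for some $\xi\in[0,\delta)_{\mathcal T}$ and $\xi'\in[0,\delta)_{\mathcal U}$, both above $\gamma$. Then it holds in $J_\gamma[z]$ for some $\xi\in b$ above $\xi_0$ and some $\xi'\in b'$ above $\xi_0'$.*

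For $\eta\in b$, the formula "$\eta<\xi$ but not $\eta<_{\mathcal T}\xi$" holds of no $\xi\in b$. By $(*)$ we get $b\subseteq[0,\delta)_{\mathcal T}$, and so $\gamma<_{\mathcal T}\delta$. The formula "there is a drop in $(\xi_0,\xi]_{\mathcal T}$" shows in the same way that $[\gamma,\delta]_{\mathcal T}$ has no drop. Thus $i=i_{\gamma\delta}$ exists, and it is the identity on $\nu_{<\gamma}=\gamma$.

Write $\gamma=i_{\eta\gamma}(\bar\gamma)$ with $\eta\in b$. If $i(\gamma)=\gamma$, then all large $\xi<_{\mathcal T}\delta$ satisfy
$$\eta<_{\mathcal T}\xi\ \text{ and }\ i_{\eta\xi}(\bar\gamma)<\nu_{<\xi}.$$
By $(*)$ some $\xi\in b$ satisfies this too. Then $i_{\xi\gamma}$ fixes $i_{\eta\xi}(\bar\gamma)$, so $i_{\eta\gamma}(\bar\gamma)<\gamma$, which is false. Hence $\operatorname{crit}(i)=\gamma$. Likewise $i'=i'_{\gamma\delta}$ exists and has critical point $\gamma$.

Let $E$ and $F$ be the first extenders used in $i$ and $i'$. They are applied without dropping, so $M_\gamma$, $N_\gamma$ and $Q$ have the same subsets of $\gamma$. Let $X\subseteq[\gamma]^k$ belong to these models, and write $X=i_{\eta\gamma}(Y)=i'_{\eta'\gamma}(Y')$ with $\eta\in b$ and $\eta'\in b'$.

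Suppose $i(X)$ and $i'(X)$ differ on $[\delta]^k$. Then all large $\xi,\xi'$ on the branches to $\delta$ satisfy:

> $\eta<_{\mathcal T}\xi$ and $\eta'<_{\mathcal U}\xi'$, and some $a\in[\min(\nu_{<\xi},\nu'_{<\xi'})]^k$ lies in exactly one of $i_{\eta\xi}(Y)$ and $i'_{\eta'\xi'}(Y')$.

By $(*)$ this holds for some $\xi\in b$ and $\xi'\in b'$. But $i_{\xi\gamma}$ and $i'_{\xi'\gamma}$ fix $a$ and send these two sets to $X$, which is a contradiction.

So $i(X)$ and $i'(X)$ agree on $[\delta]^k$ for every such $X$. By (T1), $E$ and $F$ therefore agree below $\min(\nu(E),\nu(F))$. This contradicts (T3). ∎

**Corollary 4.6.** *Let $\alpha\ge1$, and suppose no inner model containing $x$ has a cardinal of depth $\alpha$. Let $\delta\in D_{\alpha+1}(z)$ be countable. If one of $M,N$ is iterable, then the process stops before $\delta$ and does not fail on the iterable side.*

*Proof.* Say $M$ is iterable. As long as $\mathcal T$ follows its iteration strategy, no $M_\xi|\kappa_\xi$ has a cardinal of depth $\alpha$. Otherwise, iterating $E_\xi$ and its images through the ordinals would leave behind an inner model with such a cardinal.

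By Corollary 4.2, at each limit length reached before stage $\delta$ the strategy's branch is the only cofinal branch. It is thus $\Delta^1_1$ over the countable structure $(\operatorname{lh}\mathcal T,<,<_{\mathcal T})$. It therefore belongs to every admissible set containing that structure [1, IV.3], and the process chooses it. So there is no failure on this side before $\delta$.

If the process did not stop before $\delta$, Theorem 4.5 and Lemma 4.3 would give a cardinal of depth $\alpha$ in some $M_\xi|\kappa_\xi$. ∎

## 5. Strong Cardinals from Determinacy

### 5.1 Computing the Bound

The pairs $J_\gamma[z]\prec_{\Sigma_1}J_\delta[z]$ are found by a non-monotone induction, which we must express by monotone fixed points. Reductions of this kind go back to Harrington and Kechris [6]. The stage comparison argument below adapts Kreutzer's [9].

Let $\mathrm{Th}_\xi$ be the $\Sigma_1$ theory of $(J_\xi[z],\in,z)$, with $\mathrm{Th}_0=\varnothing$. The letters $u,v,w$ in the next lemma range over $\Sigma_1$ sentences.

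**Lemma 5.1.** *Let $d:\mathcal P(\omega)\to\omega_1$ satisfy $d(y)\in D_1(y)$ for all $y$. Suppose that the relation*
$$\psi(z,X,u,v)\iff\exists\xi<d(z\oplus X)\ \bigl(J_\xi[z]\models u\wedge\neg v\bigr)$$
*is $\check{\mathbf R}_\beta$. Then there is a $\mathbf\Delta_{\beta+1}$ function $z\mapsto X(z)$ such that, with $\delta=d(z\oplus X(z))$, some $\gamma<\delta$ satisfies $J_\gamma[z]\prec_{\Sigma_1}J_\delta[z]$.*

*Proof.* The theories $\mathrm{Th}_\xi$ increase and are eventually constant. So there is a least $\gamma$ with $\mathrm{Th}_{d(z\oplus \mathrm{Th}_\gamma)}\subseteq \mathrm{Th}_\gamma$. Put $X(z)=\mathrm{Th}_\gamma$.

By condensation and minimality, $J_\gamma[z]$ is the image of $\omega$ under its canonical $\Sigma_1$ Skolem function. It therefore has a copy recursive in $\mathrm{Th}_\gamma$, whence $\gamma<\delta$. Since $\mathrm{Th}_\delta=\mathrm{Th}_\gamma$ and the Skolem function is uniform, $J_\gamma[z]\prec_{\Sigma_1}J_\delta[z]$.

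It remains to find the complexity of $X(z)$. Let $|u|$ be the least $\xi$ with $u\in \mathrm{Th}_{\xi+1}$, or $\infty$ if there is none. Then $\psi(z,X,u,v)$ says that $|u|<|v|$ and $|u|<d(z\oplus X)$. The choice of $\gamma$ gives
$$u\in \mathrm{Th}_\gamma\implies|u|<d(z\oplus \mathrm{Th}_{|u|}),\tag{1}$$
$$u\notin \mathrm{Th}_\gamma\implies|u|\ge d(z\oplus \mathrm{Th}_\gamma).\tag{2}$$

Let $C=\{(u,v):u\in \mathrm{Th}_\gamma\text{ and }|u|<|v|\}$. For a relation $Y$ write $Y_v=\{u:(u,v)\in Y\}$. Thus $C_v=\mathrm{Th}_{|v|}$ if $v\in\mathrm{Th}_\gamma$, and $C_v=\mathrm{Th}_\gamma$ otherwise. Taking $v$ to be a false sentence, we see that it suffices to show that $C$ is a $\mathbf\Delta_{\beta+1}$ function of $z$.

Suppressing the arguments $z,\neg z$, choose $\Psi\in\mathcal I_\beta$ with $\Psi(X,\neg X)=\{(u,v):\psi(z,X,u,v)\}$. Define
$$\Theta(Y,Z)=\{(u,v):(u,v)\in\Psi(Y_u\cap Y_v,\neg Z_u)\},\qquad A(Z)=\operatorname{lfp}\Theta(\cdot,Z).$$
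Then $A(Z)=B(\neg Z)$ for some $B\in\mathcal I_\beta$. So $A$ reverses inclusion, and both $A^2=B\circ B^\circ$ and its dual are in $\mathcal I_{\beta+1}$. We finish by proving that $C=\operatorname{lfp}A^2=\operatorname{gfp}A^2$.

*First, $A(C)=C$.* If $(u,v)\in\Theta(C,C)$, then $\psi(z,C_u,u,v)$ holds by monotonicity. So $|u|<|v|$, and $u\in \mathrm{Th}_\gamma$ by (2). This gives $A(C)\subseteq C$. The reverse inclusion follows from (1) by induction on $|u|$.

*Next, $C=\operatorname{lfp}A^2$.* Put $L=\operatorname{lfp}A^2\subseteq C$ and $H=A(L)$, so that $L=A(H)$. We show by induction on $\xi=|u|$ that each $(u,v)\in C$ lies in $L$. The induction hypothesis says that $\mathrm{Th}_\xi\subseteq L_w$ whenever $|w|\ge\xi$.

We claim that $H_u\subseteq \mathrm{Th}_\xi$. If not, consider the first step of the iteration of $\Theta(\cdot,L)$ at which a pair $(w,u)$ with $|w|\ge\xi$ appears. Let $Y$ be the preceding stage. Then
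$$(w,u)\in\Psi(Y_w\cap Y_u,\neg L_w)\subseteq\Psi(\mathrm{Th}_\xi,\neg \mathrm{Th}_\xi).$$
This gives $|w|<|u|=\xi$, a contradiction.

By (1), the claim and the induction hypothesis,
$$(u,v)\in\Psi(\mathrm{Th}_\xi,\neg \mathrm{Th}_\xi)\subseteq\Psi(L_u\cap L_v,\neg H_u).$$
So $(u,v)\in\Theta(L,H)=L$.

Finally, $A$ is an order-reversing involution on the fixed points of $A^2$. Hence $\operatorname{gfp}A^2=A(L)=C$. ∎

**Lemma 5.2.** *For $1\le\alpha<\omega_1$ there is a $\mathbf\Delta_\alpha$ function $c_\alpha$ such that, for every $z$, $c_\alpha(z)$ codes a wellordering whose type lies in $D_{1+\alpha}(z)$.*

*Proof.* We first describe a way of combining functions. Let $f_0,f_1,\dots$ be $\mathbf\Delta_\alpha$ functions such that $f_k(y)$ always codes an ordinal in $D_1(y)$. Put $z_0=z$ and $z_{k+1}=z_k\oplus f_k(z_k)$. The ordinals coded by the $f_k(z_k)$ increase and are additively closed, so their sum is their supremum. By (R1), a code for this supremum is a $\mathbf\Delta_\alpha$ function of $z$. Call it the *iteration* of the $f_k$.

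Suppose $\alpha=\beta+1$. If $\beta>0$, let $d(y)$ be the ordinal coded by $c_\beta(y)$. The relation $\psi$ of Lemma 5.1 is then $\check{\mathbf R}_\beta$ by (R1). If $\beta=0$, let $d(y)=\omega_1^y$. Then $\psi$ is $\Pi^1_1$, and a code for $d(y)$ is computable from the hyperjump of $y$.

In both cases Lemma 5.1 gives a $\mathbf\Delta_\alpha$ function $f$ such that $f(y)$ codes some $\delta\in D_{1+\beta}(y)$, with $J_\gamma[y]\prec_{\Sigma_1}J_\delta[y]$ for some $\gamma\in[\omega_1^y,\delta)$. Let $c_\alpha$ be the iteration of $f,f,\dots$. It is as required by the remarks after Definition 4.4.

Suppose $\alpha$ is a limit. Let $f$ be the iteration of a sequence listing each earlier $c_\beta$ infinitely often. Then $f(z)$ codes a member of $\bigcap_{1\le\beta<\alpha}D_\beta(z)$, because these classes are closed. Again let $c_\alpha$ be the iteration of $f,f,\dots$. ∎

### 5.2 The Game

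We use the $\Sigma^1_3$ correctness of $K^c$, relativised to a real [18, §2 and Theorem 7.9], in the following form.

**Theorem 5.3** (Steel). *Suppose there are two measurable cardinals, and no inner model containing $x$ has a Woodin cardinal. Then each nonempty $\Pi^1_2(x)$ set of reals has a member in $K^c(x)$, and hence in an iterable $\omega$-premouse over $x$.*

The game below is of the kind introduced by Friedman [3] and applied to mice in [17, 21].

*Proof of Theorem 1.2(b).* Assume $\mathrm{Det}(\mathbf\Delta_{\alpha+1})$, and suppose no inner model containing $x$ has a cardinal of depth $1+\alpha$. Increasing $x$, we may assume that it computes a code for $c=c_{\alpha+1}$ and a wellordering of type $\alpha+\omega$.

Players I and II play $s,t\in2^\omega$, one bit at a time. Call a real *legal* if it is the complete theory of an $\omega$-premouse over $x$. Such a premouse is the term model of its theory, so legality is $\Pi^1_1(x)$. The winner is decided as follows.

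1. If $s$ is illegal, I loses. Otherwise, if $t$ is illegal, II loses.
2. Suppose $s=\mathrm{Th}(M)$ and $t=\mathrm{Th}(N)$. If $N\trianglelefteq M$, I wins. If $M\triangleleft N$, II wins.
3. In the remaining case, let $z=x\oplus s\oplus t$ and let $\delta$ be the ordinal coded by $c(z)$. Then I loses just when the comparison process fails on the side of $M$ before stage $\delta$.

Since $\delta$ is a limit of $z$-admissibles, the condition in clause 3 is first order over $J_\delta[z]$. It is therefore $\Pi^1_1$ in $z$ and $c(z)$. The payoff is thus $\mathbf\Delta_{\alpha+1}$ by (R1), and $\Delta^1_2(x)$ by (R3). So there is a winning strategy $\tau$, and being a winning strategy is a $\Pi^1_2(x)$ property.

The class $\mathbf\Delta_1$ includes the difference hierarchy on $\mathbf\Pi^1_1$. By Martin's theorem from Section 1, some inner model $W$ containing $x$ and $\tau$ has two measurable cardinals. No inner model containing $x$ has a Woodin cardinal, since that would give cardinals of every countable depth.

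By Theorem 5.3 in $W$ and Shoenfield absoluteness, there is a winning strategy $\sigma$ in an $\omega$-premouse $M^*$ which is iterable in $W$. Let the opponent play $\mathrm{Th}(M^*)$ against $\sigma$. Since $M^*$ is pointwise definable, $\sigma\le_T\mathrm{Th}(M^*)$. So the whole play is recursive in $\mathrm{Th}(M^*)$. As $\sigma$ wins, its response is the theory of an $\omega$-premouse $N^*$.

Suppose clause 3 applies. We have $c(z)\in W$ by (R3), so Corollary 4.6 applies in $W$, for depth $1+\alpha$. The process is defined in $L[z]$, so it is the same in $W$ and $V$. It stops before $\delta$, it does not succeed by (T4), and it does not fail on the side of $M^*$. It therefore fails on the side of $N^*$ alone. Then $\sigma$ loses, whichever player it belongs to.

So clause 2 applies, and $M^*\trianglelefteq N^*$. If $M^*\triangleleft N^*$, then $\mathrm{Th}(M^*)$ and its Turing jump are definable over $N^*$. This gives
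$$\mathrm{Th}(M^*)'\le_T\mathrm{Th}(N^*)\le_T\mathrm{Th}(M^*),$$
which is impossible.

Thus $M^*=N^*$, the strategy $\sigma$ belongs to I, and $s=t$. The play is then the one in which II copies the moves of $\sigma$, so $\mathrm{Th}(M^*)\le_T\sigma$. Since $\sigma\in M^*$, this contradicts the undefinability of truth. ∎

*Remark.* Martin's theorem can be replaced here by results of Harrington [5] and Steel and Welch [20]. These show that $K(x)$ is $\Sigma^1_3$ correct if $\mathrm{Det}(\mathbf\Pi^1_1)$ holds and no inner model containing $x$ has two measurable cardinals. The same game, with $\alpha=0$, then gives a contradiction.

### 5.3 The Equivalences

*Proof of Theorem 1.1.* Part 1 follows from Theorem 1.2(a), since infinitely many strong cardinals give a cardinal of every depth. Part 2 follows from Corollary 3.5, Theorem 1.2(b) with $\alpha=n-1$, and the description of finite depth in Section 2.2.

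The forward implication of part 4 is Theorem 1.2(b). For that of part 3, take an inner model containing the given real, with a chain $\kappa_0<\dots<\kappa_{n+1}$ witnessing depth $n+1$. There $\kappa_n$ is measurable and $V_{\kappa_n}$ has $n$ strong cardinals. Iterating a measure on $\kappa_n$ through the ordinals leaves an inner model with $n$ strong cardinals.

For the converses, let $A\in\mathbf R_\alpha$. Take an inner model which contains a code for $A$ and has a cardinal of depth $\alpha+1$ (for part 3, one with $\alpha+1$ strong cardinals). By Theorem 1.2(a) or Corollary 3.5, this model has a winning strategy for the game with that code. By (R3) and Shoenfield absoluteness, the strategy wins in $V$. ∎

## 6. Conclusions and Open Questions

The argument just given applies at every limit ordinal $\lambda\le\omega_1$. Determinacy for $\bigcup_{\alpha<\lambda}\mathbf R_\alpha$ holds if and only if, for each $\alpha<\lambda$, every real lies in an inner model with a cardinal of depth $\alpha$.

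At a single finite level we have found the least number of strong cardinals that suffices, but not an equivalence. Which mice correspond exactly to $\mathrm{Det}(\mathbf R_n)$? The proof of Theorem 3.1 and Neeman's theorem suggest $n$ cardinals which are strong past a cardinal $\kappa$ with $o(\kappa)=\kappa^{++}$.

Our lower bound uses boldface determinacy to place a winning strategy in a model with two measurable cardinals. We do not know whether lightface determinacy at all finite levels already yields inner models with $n$ strong cardinals for every $n$.

Finally, Burgess [2] showed that the R-sets are those obtained by applying the game quantifier to $\mathbf\Delta^0_3$ sets. What is the strength of determinacy for the class obtained in the same way from $\mathbf\Sigma^0_3$? Lemma 3.4 depends on each integer entering the induction only once, so a further idea seems to be needed.
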